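\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{Aone}{A.1}
\newtheorem*{Atwo}{A.2}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bw}{\bar w}
\newcommand{\into}{\int_0^1}
\newcommand{\jD}{\langle D\rangle}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Exact controllability of the Prandtl equations]{Exact controllability of the Prandtl equations by suction and blowing at the wall}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 93B05, 76D10; Secondary 35K65, 35H10}
\keywords{Prandtl equations, Crocco equation, degenerate parabolic equations, controllability, minimal time}

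\begin{abstract}
We prove that the two-dimensional unsteady Prandtl system, controlled by the normal velocity at the wall, is exactly controllable to a class of monotone, tangentially analytic trajectories that includes the Blasius flow. The outer velocity $U(x)$, $0\le x\le L$, may accelerate or decelerate. Large monotone perturbations are removed in finite time, without separation. For small perturbations the minimal control time is $\int_0^L dx/U(x)$. The proof rests on a retarded time variable, which lowers the critical degeneracy of the Crocco equation, and on a weighted hypoelliptic estimate.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the exact controllability of the Prandtl system
\begin{equation}\label{prandtl}
\left\{\begin{array}{ll}
u_t+uu_x+vu_y-u_{yy}=UU',\quad u_x+v_y=0, & t>0,\ 0<x<L,\ y>0,\\
u|_{y=0}=0,\quad v|_{y=0}=\bar v+h,\quad u|_{y=\infty}=U(x),\\
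u|_{x=0}=\bar u|_{x=0},\quad u|_{t=0}=u_0 .
\end{array}\right.
\end{equation}
Here $U$ is the outer velocity and $\bar u$ is a target trajectory, with normal velocity $\bar v$ at the wall. The control $h(t,x)$ is an additional suction or blowing. Once $v$ is eliminated, \eqref{prandtl} is a degenerate parabolic equation with the nonlocal term $u_y\int_0^yu_x$.

We consider monotone layers, $u_y>0$. As in \cite{OS,XZ}, we understand \eqref{prandtl} through Crocco's variables
\[
\xi=\int_0^x\frac{ds}{U(s)},\qquad \eta=\frac uU,\qquad w(t,\xi,\eta)=\frac{u_y}U ,
\]
from which $u$ is recovered by $y=\int_0^{u/U}d\eta/w$. Set
\[
T_*=\int_0^L\frac{dx}{U(x)},\quad r=1-\eta,\quad b(\xi)=U'(x),\quad \beta=(1-\eta^2)b,\quad Y=\partial_t+\eta\partial_\xi .
\]
Thus $T_*$ is the time the outer flow takes to travel along the wall. For $(\xi,\eta)\in\Omega:=(0,T_*)\times(0,1)$ the system becomes
\begin{equation}\label{crocco}
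\left\{\begin{array}{l}
Yw+\beta w_\eta+\eta bw-w^2w_{\eta\eta}=0,\\
(w_\eta+b/w)|_{\eta=0}=\bar v+h,\quad w|_{\eta=1}=0,\\
w|_{\xi=0}=\bw|_{\xi=0},\quad w|_{t=0}=w_0 .
\end{array}\right.
\end{equation}
The outer flow and the target are subject to the following conditions.

\begin{Aone}
The function $U$ is positive and real analytic on $[0,L]$.
\end{Aone}

\begin{Atwo}
The target $\bw\in C^2([0,\infty)\times[0,T_*]\times[0,1))$ solves the first line of \eqref{crocco}, and $\bar v=(\bw_\eta+b/\bw)|_{\eta=0}$. Moreover $\bw=W(\eta)\sqrt{m(t,\xi,\eta)}$ where, for some $C_0$:
\begin{enumerate}[\rm(i)]
\item $W\in C^2([0,1))$ is concave and constant near $0$, and
\[
C_0^{-1}r\le W\le C_0\,r\sqrt{\log(e/r)},\qquad |WW''|\le C_0;
\]
\item $m\ge C_0^{-1}$, and for each $\eta$ the functions $m$ and $Wm_\eta$ extend holomorphically in $(t,\xi)$ to the complex $C_0^{-1}$-neighbourhood of $[0,\infty)\times[0,T_*]$, where they are bounded by $C_0$.
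\end{enumerate}
\end{Atwo}

\begin{rem}
For $U=1$, the asymptotic suction profile $\bar u=1-e^{-y}$ gives $\bw=r$. The Blasius flow $\bar u=f'(y/\sqrt{x+x_0})$, $x_0>0$, gives $\bw=W_B(\eta)/\sqrt{x+x_0}$, where $W_BW_B''=-\eta/2$ and $W_B\sim r\sqrt{\log(1/r)}$ as $r\to0$. Both satisfy A.2: take $W=r$, respectively $W=W_B$, near $\eta=1$. No sign is imposed on $U'$, so adverse pressure gradients are allowed.
\end{rem}

Our aim is to find $h$ such that $w(T)=\bw(T)$, that is, $u(T,x,y)=\bar u(T,x,y)$ for $0<x<L$ and all $y>0$.

This problem is one of the original motivations of the control theory of degenerate parabolic equations. For the operator $\partial_t-\partial_x(x^\alpha\partial_x)$, null controllability holds if $\alpha<2$ and fails if $\alpha\ge2$; see \cite{ACF,CMV04,CMV08}. Our starting point is the paper of Demarque, L\'imaco and Viana \cite{DLV}, which cites the same motivation. They obtain a local result for a weakly degenerate equation whose diffusion depends on the integral of the state, and they ask about stronger degeneracies, boundary controls and large data.

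Problem \eqref{crocco} combines these three features, and it lies outside that theory. Up to a logarithm, the diffusion $w^2$ vanishes at $\eta=1$ with the forbidden exponent $\alpha=2$. There is no diffusion in $\xi$, and the transport speed vanishes at the wall. Finally, the equation is quasilinear.

The closest earlier results concern linear models.
\begin{itemize}
\item Martinez, Raymond and Vancostenoble \cite{MRV} proved regional null controllability for the constant coefficient operator $\partial_t+\partial_\xi-\partial_\eta^2$.
\item Buchot and Raymond \cite{BR06,BR11} studied well-posedness and feedback control for the linearized Crocco equation.
\item Beauchard \cite{Bea} proved null controllability for the Kolmogorov operator $Y-\partial_\eta^2$, periodic in $\xi$, with Dirichlet conditions in $\eta$ and a control in a strip.
\end{itemize}
We know of no earlier exact controllability theorem for \eqref{prandtl}, or even for its linearization.

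Our first observation is that, in the \emph{retarded time} $\tau=t-\xi$,
\begin{equation}\label{retarded}
Y=r\,\partial_\tau+\eta\,\partial_\xi .
\end{equation}
As an evolution in $\tau$, the equation has diffusion $w^2/r$, whose degeneracy is subcritical. In particular the region $r<r_0$ relaxes at the rate $1/r_0$. Controllability in a short retarded time is controllability in any time $T>T_*$.

The main analytic tool is a weighted estimate, uniform up to $\eta=1$, which gains $2/3$ of a derivative in $(\tau,\xi)$. It makes solutions smooth enough for the equation to be integrated sideways, from $r=r_0$ down to the wall. That operation is local in $(\tau,\xi)$, so it respects the inflow condition.

Several ingredients come from elsewhere. Sideways integration in Gevrey classes goes back to Jones \cite{Jon} and Littman \cite{Lit}, and underlies the flatness method \cite{MRR}. The comparison between a dissipation of order $2/3$ and a cost of order $1/2$ appears in \cite{Bea}. Our final iteration is modelled on \cite{LR,LTT}. Barriers and $L^1$ estimates for \eqref{crocco} are classical tools \cite{OS,XZ}.

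Solutions of \eqref{crocco} are defined in Section \ref{sec2}; for given $w_0$ and $h$ there is at most one. We prove the following.

\begin{thm}\label{main}
Assume A.1 and A.2. For $M>1$, let $\mathcal K_M$ be the set of measurable $w_0$ such that $M^{-1}\le w_0/\bw(0)\le M$ in $\Omega$.
\begin{enumerate}[\rm(i)]
\item For every $M$ there is $T_M$ such that, for each $w_0\in\mathcal K_M$, some control $h\in L^\infty$ yields a solution of \eqref{crocco} with $w(T_M)=\bw(T_M)$.
\item For every $M$ and every $T>T_*$ there is $\ep>0$ such that, for each $w_0\in\mathcal K_M$ with $\|w_0/\bw(0)-1\|_{L^2(\Omega)}\le\ep$, some control $h\in L^\infty$ yields a solution with $w(T)=\bw(T)$.
\item If $T<T_*$, $\ep>0$ and $w_0=(1+\ep\xi)\bw(0)$, then no solution with $h\in L^2$ satisfies $w(T)=\bw(T)$.
\end{enumerate}
In {\rm(i)} and {\rm(ii)} the ratio $w/\bw$ stays between two positive constants, so the layer never separates.
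\end{thm}

Section \ref{sec2} deals with well-posedness and with a stabilizing feedback. Section \ref{sec3} treats the linearized problem, and Section \ref{sec4} proves Theorem \ref{main}. The hypoelliptic estimate is proved in Appendix \ref{app}.

\section*{Further Comments}

\begin{enumerate}
\item Our control is $h=\Gamma(w-\bw)|_{\eta=0}+g$, where $\Gamma$ is a constant and $g$ is smooth. The first term is a suction proportional to the deficit of wall shear, and it prevents separation. The second turns convergence to the target into exact arrival.
\item The control has to act arbitrarily close to the inlet. Indeed, \eqref{L1} below shows that it has no influence upstream of its support.
\item We do not decide the case $T=T_*$, nor whether $T_M$ can be chosen independently of $M$. We also do not know whether a merely smooth target can be reached. No regularity is required of the initial state.
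\end{enumerate}

\section{Preliminary Results}\label{sec2}

Let $V=\{\phi\in H^1(0,1):\phi(1)=0\}$, with $\|\phi\|_V=\|\phi_\eta\|_{L^2}$, and let $H=L^2((0,1),d\eta/r)$. The Hardy and Cauchy--Schwarz inequalities give
\begin{equation}\label{hardy}
\|\phi\|_H\le\|\phi/r\|_{L^2}\le2\|\phi\|_V,\qquad |\phi|\le\sqrt r\,\|\phi\|_V .
\end{equation}
By concavity $r|W'|\le W$. Hence A.2 implies that $\bw$ is comparable to $W$, that $\bar v$ is bounded, and that
\begin{equation}\label{wbar}
|Y\bw|+r|\bw_\eta|\le C\bw .
\end{equation}
We measure the perturbation by
\[
z=w-\bw,\qquad p=\frac1{\bw}-\frac1w,\qquad \zeta=\bw p=\frac zw .
\]
Dividing \eqref{crocco} by $w^2$ gives $Yp+\eta bp=(z_\eta-\beta p)_\eta$, with $z_\eta-\beta p=h$ at $\eta=0$.

Let $Q_T=(0,T)\times(0,T_*)$ and $h\in L^2(Q_T)$. We call $w$ a \emph{solution} of \eqref{crocco} if $w/\bw$ lies between two positive constants and belongs to $C([0,T];L^2(\Omega))$, if $w(0)=w_0$ and $z\in L^2(Q_T;V)$, and if for all $\phi\in V$
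\begin{equation}\label{weak}
\partial_t\into p\phi+\partial_\xi\into\eta p\phi+\into\big[\eta bp\phi+(z_\eta-\beta p)\phi_\eta\big]=-h\phi(0)
\end{equation}
in $\mathcal D'((0,T)\times(-\infty,T_*))$. Here $p,z,h$ are extended by zero to $\xi<0$, which encodes the inflow condition. Integrals $\into$ are always taken in $\eta$.

\begin{lem}\label{kato}
{\rm(a)} Let $w_1,w_2$ be solutions with controls $h_1,h_2$, and put $q=(p_1-p_2)^+$ and $A=w_1w_2$. For $0\le\phi\in C^1(\R^2;V)$,
\begin{multline}\label{katoineq}
\partial_t\into q\phi+\partial_\xi\into\eta q\phi+\into(Aq)_\eta\phi_\eta\\
\le\into q\,(Y\phi+\beta\phi_\eta-\eta b\phi)+(h_2-h_1)\big(\one_{\{w_1>w_2\}}\phi\big)\big|_{\eta=0}.
\end{multline}
{\rm(b)} Let $w$ be a solution and let $E=-\log(1-\zeta)-\zeta$, which is comparable to $\zeta^2$. With $C$ depending on the bounds for $w/\bw$,
\begin{equation}\label{entropy}
\partial_t\into E+\partial_\xi\into\eta E+\frac34\|z\|_V^2\le C\into E-h\,z|_{\eta=0}.
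\end{equation}
\end{lem}

\begin{proof}
Convolution in $(t,\xi)$ commutes with $Y$, and $p_\eta$ is square integrable away from $\eta=1$. So we may test the equation with smooth functions of $p$, cut off near $\eta=1$, and use the chain rule for $Y$. The cut-off is then removed by \eqref{hardy}, since $|p|\le C/r$.

For (a), put $d=p_1-p_2$, so that $z_1-z_2=Ad$. Test the difference of the equations with $S_n'(d)\phi$, where $S_n(d)\to d^+$ and $0\le S_n''\le2n\one_{(0,1/n)}$. The term containing $S_n''$ is
\[
\into S_n''(d)\big(Ad_\eta^2+(A_\eta-\beta)\,d\,d_\eta\big)\phi .
\]
Its first part is nonnegative. Its second part tends to zero in $L^1$ by dominated convergence. This gives \eqref{katoineq}.

For (b), regard $E$ as a function of $(t,\xi,\eta,p)$ and test with $\partial_pE=z$. By \eqref{wbar}, the explicit dependence on $(t,\xi)$ contributes $O(\zeta^2)$. It remains to note that $|pz|\le C\zeta^2$ and $|\beta p|\le C|\zeta|$.
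\end{proof}

For $\phi=r$, the last term on the left of \eqref{katoineq} equals $Aq|_{\eta=0}\ge0$. Therefore
\begin{equation}\label{L1}
\partial_t\into rq+\partial_\xi\into\eta rq\le C\into rq+(h_2-h_1)\one_{\{w_1>w_2\}}\big|_{\eta=0},
\end{equation}
and uniqueness follows from Gronwall's lemma. We now close the loop by setting
\begin{equation}\label{feedback}
h=\Gamma z|_{\eta=0}+g .
\end{equation}

\begin{prop}\label{wp}
For every $M$ there are $\Gamma,M',C,c>0$ with the following properties. If $w_0\in\mathcal K_M$ and $|g|\le1$, then \eqref{crocco}, \eqref{feedback} has a unique solution for all $t\ge0$, and $1/M'\le w/\bw\le M'$. Its restriction to $\{t-\xi<s\}$ depends only on $w_0$ and on the restriction of $g$ to that set. If $g=0$, then
\begin{equation}\label{decay}
\|\zeta(t)\|_{L^2(\Omega)}\le Ce^{-ct}.
\end{equation}
\end{prop}

\begin{proof}
Wherever $g_1=g_2$, the last term of \eqref{L1} is nonpositive. Multiply \eqref{L1} by a nonincreasing cut-off $\theta(t-\xi)$, for which $Y\theta=r\theta'\le0$. This gives uniqueness and the statement on dependence.

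\smallskip\noindent\textbf{Step 1: barriers.} Let $w^\pm=(Ke^{\mu\xi})^{\pm1}W$. The first line of \eqref{crocco}, evaluated at $w^\pm$ and divided by $w^\pm$, is
\[
\pm\mu\eta+\beta W'/W+\eta b-(Ke^{\mu\xi})^{\pm2}WW''.
\]
Since $W$ is constant near $0$, we have $|\beta W'/W|\le C\eta$ and $-C\eta\le WW''\le0$. So the expression has the sign $\pm$ when $\mu$ is large and $K\ge1$. Choose $K$ such that $w^-\le\bw/(2M)$ and $w^+\ge2M\bw$. Then choose $\Gamma$ so large that, at $\eta=0$,
\[
b/w^+-\bar v\le\Gamma(w^+-\bw)-1,\qquad b/w^--\bar v\ge\Gamma(w^--\bw)+1 .
\]
Now $w^+$ is a supersolution and $w^-$ is a subsolution, for every $|g|\le1$.

\smallskip\noindent\textbf{Step 2: existence.} We have $z=\bw\kappa(\bw p)$ with $\kappa(\zeta)=\zeta/(1-\zeta)$. Modify $\kappa$ outside the range allowed by the barriers, so that $\kappa'>0$ on $\R$ and $\kappa''\in C_c^\infty$. Fix $\eta_1<1$ and work on $0<\eta<\eta_1$, with $p=0$ at $\eta_1$. There
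\[
z=\bw^2\frac{\kappa(\zeta)}\zeta\,p,\qquad
z_\eta=\bw^2\kappa'(\zeta)p_\eta+\bw\bw_\eta\Big(\kappa'(\zeta)+\frac{\kappa(\zeta)}\zeta\Big)p .
\]
Freezing $\zeta$ gives a linear problem with bounded coefficients, uniformly elliptic in $\eta$. Pose it for $\xi\in\R$, extending the coefficients with the same bounds and the data by zero. By Lions' lemma and convolution in $\xi$, it has a unique solution in $L^2_{t,\xi}H^1_\eta\cap C_tL^2$. This solution vanishes for $\xi<0$ and obeys bounds independent of the frozen function.

Bounds for $p$ in $L^2_{t,\xi}H^1_\eta$ and for $Yp$ in $L^2_{t,\xi}H^{-1}_\eta$ imply a bound in $H^{1/3}_{\rm loc}$ \cite{Bou}. Together with the energy bounds, this makes the solution map compact in $L^2(Q_T\times(0,\eta_1))$. It is continuous by uniqueness, so Schauder's theorem gives a fixed point.

The proof of \eqref{L1} applies to the modified $\kappa$ and compares this fixed point with the barriers. For that purpose, continue $p^\pm$ to $\xi<0$ independently of $\xi$; the test function $S_n'(d)\phi$ vanishes there. We obtain $w^-\le w\le w^+$, so the modification of $\kappa$ is inactive.

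By \eqref{entropy}, $z$ extended by zero is bounded in $L^2(Q_T;V)$ uniformly in $\eta_1$. The same compactness lets us pass to the limit $\eta_1\to1$. Locally in $\eta<1$ and $\xi<T_*$, the limit solves a linear problem of the above type with the prescribed initial datum. Since $\zeta$ is bounded, this gives continuity in time in $L^2(\Omega)$.

\smallskip\noindent\textbf{Step 3: decay.} Let $g=0$. Add \eqref{katoineq} for the pairs $(w,\bw)$ and $(\bw,w)$, with $\phi=e^{-\mu\xi}(1-\eta^2)$ and $\mu$ large. The wall terms are nonpositive, and
\[
\into|z|_\eta\phi_\eta=2e^{-\mu\xi}\into|z|\ge c\into r|p|\phi,\qquad
Y\phi+\beta\phi_\eta-\eta b\phi=-\eta(\mu+3b)\phi\le-\eta\phi .
\]
As $r+\eta=1$, it follows that $\int_\Omega r|p|$ decays exponentially. Finally $r|p|\ge c|\zeta|/\sqrt{\log(e/r)}$ and $\zeta^2\le C|\zeta|^{1/2}$, so \eqref{decay} follows by Cauchy--Schwarz.
\end{proof}

Until the end of Section \ref{sec42} we fix $M$ and $\Gamma$, and constants may depend on them. For an interval $J\subset[0,\infty)$, let $|z|_{V,J}$ and $|z|_{H,J}$ be the $L^2$ norms of $z$ over $\{\tau\in J,\ 0<\xi<T_*\}$ with values in $V$ and $H$.

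Under \eqref{feedback} we have $-hz|_{\eta=0}\le\frac14\|z\|_V^2+g^2$. Hence \eqref{entropy} gives
\begin{equation}\label{en1}
|z|_{V,(0,1)}\le C\|\zeta(0)\|_{L^2(\Omega)}\qquad\text{if }g=0 .
\end{equation}
Next let $0\le s<s+\delta<s'$. Multiply \eqref{entropy} by $e^{-Ct}\theta(\tau)$, where $\theta$ rises from $0$ to $1$ on $(s,s+\delta)$ and drops to $0$ at $s'$. Since $Y\theta=r\theta'$ and $\into rE\le C\|z\|_H^2$, we obtain
\begin{equation}\label{en2}
|z|_{V,(s+\delta,s')}\le C\Big(\delta^{-1/2}|z|_{H,(s,s+\delta)}+\|g\|_{L^2(\{s<\tau<s'\})}\Big).
\end{equation}
Here $C$ is uniform as long as $s'$ stays bounded.

\section{The linearized problem associated to (\ref{crocco})}\label{sec3}

In this section the variables are $(\tau,\xi)\in\R^2$, and $Y$ is given by \eqref{retarded}. We write $L^2(X)$ for $L^2(\R^2;X)$. The dual variable of $(\tau,\xi)$ is $k$, and $\Phi(D)$ is the Fourier multiplier with symbol $\Phi(k)$. Put $\rho=W^{-2}$, so that
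\begin{equation}\label{rho}
c\,r^{-3/2}\le\rho\le Cr^{-2}.
\end{equation}

Take a cut-off $0\le\chi\le1$ of Gevrey order $3/2$, equal to $1$ on $[0,1]\times[0,T_*]$ and supported in a small neighbourhood of this set. Replace $m$ by $1+\chi(m-1)$ and $b$ by $\chi b$. Each of the functions $a=m$, $1/m$, $Wm_\eta$, $b$ is then a constant plus a function whose Fourier transform is $O(e^{-c|k|^{2/3}})$, uniformly in $\eta$.

We call a real even function $\Phi$ \emph{$\nu$-slow} if $|\Phi(k)-\Phi(k')|\le\nu(1+|k-k'|^{2/3})$. For such $\Phi$ and small $\nu$, Young's inequality gives
\begin{equation}\label{comm}
\|e^{\Phi(D)}a\,e^{-\Phi(D)}-a\|_{L^2\to L^2}\le C\nu .
\end{equation}

For $0<r_0\le1$, let $I=(1-r_0,1)$ and $V_I=\{\phi\in H^1(I):\phi(1)=0\}$. The inequalities \eqref{hardy} remain true on $I$. Define
\begin{equation}\label{P}
\langle P_IZ,\phi\rangle=\int_I\Big[\rho\,\phi\,(Y+\lambda+\eta b)Z+\big((mZ)_\eta-\beta\rho Z\big)\phi_\eta\Big]d\eta ,\qquad\phi\in V_I .
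\end{equation}
When $r_0=1$ we add the term $\Gamma(mZ\phi)|_{\eta=0}$ and write $P$ for $P_I$. Since $|m_\eta|+|\beta|\rho\le C\sqrt\rho$, we can fix $\lambda$ so large that $P_I-\rho Y$ is bounded and coercive from $V_I$ to $V_I'$, uniformly in $(\tau,\xi)$ and $r_0$.

\subsection{Weighted and hypoelliptic inequalities}

\begin{prop}\label{basic}
There are $\alpha\in(0,1/6]$ and $\nu_0,c,C>0$, independent of $r_0$, with the following properties. For $F\in L^2(V_I')$ there is a unique $Z=P_I^{-1}F$ in $L^2(V_I)$, and
\begin{equation}\label{weights}
\|\theta Z\|_{L^2(V_I)}\le C\|\theta F\|_{L^2(V_I')}
\end{equation}
in each of these cases:
\begin{enumerate}[\rm(a)]
\item $\theta=e^{\Phi(D)}$, where $\Phi$ is $\nu_0$-slow;
\item $\theta=\theta(\tau)$ is bounded and $|\theta'|\le c\,\theta/r_0$;
\item $\theta=r^\alpha$.
\end{enumerate}
Moreover $P_I$ is \emph{causal}: if $O=\{\tau<\tau_1,\ \xi<\xi_1\}$ with $\tau_1,\xi_1\le\infty$, and $Z\in L^2(O;V_I)$ solves $P_IZ=0$ in $O$, then $Z=0$ in $O$.
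\end{prop}

\begin{proof}
If $Z\in L^2(V_I)$ and $\rho YZ\in L^2(V_I')$, convolution in $(\tau,\xi)$ shows that $\int_{\R^2}\langle\rho YZ,Z\rangle=0$. Hence
\begin{equation}\label{coercive}
c\|Z\|_{L^2(V_I)}^2\le\int_{\R^2}\langle P_IZ,Z\rangle .
\end{equation}
This gives uniqueness, and the same inequality for the adjoint gives existence.

For \eqref{weights}, apply \eqref{coercive} to $\theta Z$. The norm of $P_I(\theta Z)-\theta F$ in $L^2(V_I')$ is at most a small multiple of $\|\theta Z\|_{L^2(V_I)}$, and is absorbed. In case (a) this follows from \eqref{comm}; one first replaces $\Phi$ by $\min(\Phi,n)$ and then lets $n\to\infty$. In case (b) the difference is $r\rho\theta'Z$, and $r\rho\le Cr_0r^{-2}$ on $I$. In case (c) each additional term carries a factor $\alpha/r$, and we use \eqref{hardy}.

For causality, let $\theta\ge0$ be a smooth cut-off supported in $O$ and nonincreasing in both variables. Then $P_I(\theta Z)=\rho(Y\theta)Z$ with $Y\theta\le0$, so $\theta Z=0$ by \eqref{coercive}.
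\end{proof}

The next estimate is proved in Appendix \ref{app}.

\begin{prop}[Hypoelliptic estimate]\label{hypo}
If $\nu_0$ is small enough, then for all $f\in L^2(H)$, $F\in L^2(V')$ and $\nu_0$-slow $\Phi$,
\begin{align}
\|\jD^{2/3}e^{\Phi(D)}P^{-1}(r\rho f)\|_{L^2(H)}&\le C\|e^{\Phi(D)}f\|_{L^2(H)},\label{hypo1}\\
\|P^{-1}F\|_{L^2(H)}&\le C\|\jD^{-1/3}F\|_{L^2(V')}.\label{hypo2}
\end{align}
\end{prop}

\begin{lem}\label{gevrey}
Let $Z=P^{-1}F$ and $0<\delta\le1$. Suppose that $\chi(\tau)$ satisfies $\chi^{(l)}F=0$ and $|\chi^{(l)}|\le C_1(C_1l^{10/9}/\delta)^l$ for all $l\ge0$. Then, with $c,C$ depending on $C_1$,
\[
\|e^{c\delta|D|^{3/5}}(\chi Z)\|_{L^2(H)}\le C\|Z\|_{L^2(H)} .
\]
\end{lem}

\begin{proof}
All norms are those of $L^2(H)$. Fix $n\ge1$, and put
\[
\Lambda=1+\frac{\nu_0}n|D|^{2/3},\qquad a_{j,l}=\|\Lambda^j(\chi^{(l)}Z)\| .
\]
For $j\le n$ the symbol of $j\log\Lambda$ is $\nu_0$-slow. Since $P(\chi^{(l)}Z)=r\rho\chi^{(l+1)}Z$, estimate \eqref{hypo1} gives $a_{j+1,l}\le a_{j,l}+(C/n)a_{j,l+1}$. Consequently
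\[
a_{n,0}\le\sum_{l=0}^n\binom nl\Big(\frac Cn\Big)^la_{0,l}\le C_1\big(1+Cn^{1/9}/\delta\big)^n\|Z\| .
\]
Thus $\||D|^{2n/3}(\chi Z)\|\le(Cn^{10/9}/\delta)^n\|Z\|$. Interpolating with $\|\chi Z\|\le C_1\|Z\|$, we get $\||D|^{3n/5}(\chi Z)\|\le(Cn/\delta)^n\|Z\|$. Summing the exponential series proves the lemma.
\end{proof}

\subsection{A controllability result for the linear system}

Let $\gamma_0\in V'$ be the functional $\phi\mapsto\phi(0)$. What matters in the next statement is that, as $r_0\to0$, the gain is far stronger than the cost.

\begin{prop}\label{lincontrol}
Let $0<\delta\le1$ and $0<r_0\le1/e$. Let $F\in L^2(V')$ be supported in $[s,s+\delta]\times[0,\infty)$. There is $g$, supported in $\Sigma=[s+\delta,s+4\delta]\times[0,\infty)$, such that
\begin{align}
\|e^{c\delta|D|^{3/5}}g\|_{L^2(\R^2)}&\le\exp\big(C\delta^{-5}|\log r_0|^6\big)\|F\|_{L^2(V')},\label{cost}\\
\|\one_{\{\tau>s+4\delta\}}P^{-1}(F-g\gamma_0)\|_{L^2(V)}&\le C\delta^{-2}e^{-c\delta/r_0}\|F\|_{L^2(V')}.\label{gain}
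\end{align}
\end{prop}

\begin{proof}
To simplify the notation let $s=0$ and $\|F\|_{L^2(V')}=1$. Let $\chi_1,\chi_2$ be fixed functions of $\tau/\delta$, of Gevrey order $10/9$. We require $\chi_1=1$ for $\tau\le\delta$ and $\chi_1=0$ for $\tau\ge2\delta$, while $\chi_2=1$ on $[\delta,3\delta]$ and $\chi_2=0$ outside $[0,4\delta]$. With $Z=P^{-1}F$,
\[
P(\chi_1Z)=F+f,\qquad f:=r\rho\chi_1'Z .
\]
By causality $f$ is supported in $[\delta,2\delta]\times[0,\infty)$. By Lemma \ref{gevrey}, for some $\nu=c\delta\le\nu_0$,
\begin{equation}\label{source}
\|e^{\nu|D|^{3/5}}(\chi_1'Z)\|_{L^2(H)}\le C/\delta .
\end{equation}
We shall cancel $f$, up to a small error and a control, by a function $\Psi$ supported in $\Sigma$.

\smallskip\noindent\textbf{Step 1: the region $r<r_0$.} On $I=(1-r_0,1)$ set $\psi=P_I^{-1}f$ and $\Psi=\chi_2\psi$. By causality $\psi$ vanishes for $\tau<\delta$ and for $\xi<0$. So $\Psi$ is supported in $\Sigma$, and
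\[
P_I\Psi=f+F_1,\qquad F_1:=r\rho\chi_2'\psi ,
\]
where $F_1$ is supported in $\{\tau\ge3\delta\}$. Proposition \ref{basic}(b), with $\theta=\exp(c\min(\tau-2\delta,\delta)/r_0)$, gives
\begin{equation}\label{F1}
\|F_1\|_{L^2(V_I')}\le C\delta^{-2}e^{-c\delta/r_0}.
\end{equation}
We also have $\int|\widehat{\chi_2}(k_1)|e^{\nu|k_1|^{3/5}}dk_1\le C$. Hence Proposition \ref{basic}(a), \eqref{source} and \eqref{hardy} give
\begin{equation}\label{trace}
\big\|e^{\nu|D|^{3/5}}(m\Psi)|_{r=r_0}\big\|_{L^2(\R^2)}\le C/\delta .
\end{equation}

\smallskip\noindent\textbf{Step 2: the region $r>r_0$.} Put $\mathcal J=(m\Psi)_\eta-\beta\rho\Psi$. We extend $\Psi$ by solving
\begin{equation}\label{side}
\rho(Y+\lambda+\eta b)\Psi-\mathcal J_\eta=f\qquad(r_0<r<1),
\end{equation}
with $\Psi$ continuous and $\mathcal J=0$ at $r=r_0$. Let $\sigma=\log(r/r_0)\in[0,S]$, where $S=|\log r_0|$, and let $X=(X_1,X_2)=(m\Psi,r\mathcal J)$. Then \eqref{side} reads $X_\sigma=\mathsf M(\sigma)X+(0,r^2f)$, where
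\[
\mathsf MX=\Big(-X_2-r\beta\rho\,\frac{X_1}m,\ \ X_2-r^2\rho\,(Y+\lambda+\eta b)\frac{X_1}m\Big).
\]
For $0<\mu\le\nu$, consider the norms
\[
\|X\|_\mu=\|\jD^{1/2}e^{\mu|D|^{3/5}}X_1\|_{L^2}+\|e^{\mu|D|^{3/5}}X_2\|_{L^2}.
\]
Multiplication by $b$ or $1/m$ is uniformly bounded for these Fourier weights, and $r^2\rho$ is bounded. So $\mathsf M$ loses half a derivative in this scale, and
\[
\|\mathsf MX\|_{\mu'}\le C(\mu-\mu')^{-5/6}\|X\|_\mu\qquad(\mu'<\mu).
\]
Define
\[
X^{(0)}(\sigma)=X(0)+\int_0^\sigma(0,r^2f),\qquad X^{(n+1)}(\sigma)=\int_0^\sigma\mathsf MX^{(n)} .
\]
By \eqref{source} and \eqref{trace}, $\|X^{(0)}\|_{\nu/2}\le C\delta^{-2}$. Dividing $[\nu/4,\nu/2]$ into $n$ equal parts, we find
\[
\|X^{(n)}(\sigma)\|_{\nu/4}\le C\delta^{-2}\frac{(CS)^n}{n!}\Big(\frac{4n}\nu\Big)^{5n/6}
\le C\delta^{-2}\frac{(CS\nu^{-5/6})^n}{(n!)^{1/6}} .
\]
Thus $X=\sum_nX^{(n)}$ solves the problem, and $\|X\|_{\nu/4}\le\exp(CS^6\delta^{-5})$. Since $\mathsf M$ is a differential operator in $(\tau,\xi)$, every $X^{(n)}$ is supported in $\Sigma$. Hence so is $X$.

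\smallskip\noindent\textbf{Step 3: the control.} Set $g=(\Gamma X_1-X_2)|_{\eta=0}$, which satisfies \eqref{cost}. We have $\Psi\in L^2(V)$, and integration by parts on $(0,1-r_0)$ gives $P\Psi=f+F_1+g\gamma_0$. Therefore
\[
P^{-1}(F-g\gamma_0)=\chi_1Z-\Psi+P^{-1}F_1 .
\]
The first two terms vanish for $\tau>4\delta$, so \eqref{gain} follows from \eqref{F1}.
\end{proof}

\section{Main Result}\label{sec4}

\subsection{The nonlinear remainder}

Let $w$ be a solution given by Proposition \ref{wp}, and put
\[
Z=e^{-\lambda t}W^2p,\qquad N=z^2/w .
\]
Then $z=e^{\lambda t}mZ+N$. We have $N_\eta=2\zeta z_\eta-\zeta^2(\bw_\eta+z_\eta)$, so \eqref{wbar} gives
\begin{equation}\label{N}
|N_\eta|\le C|\zeta|\,\big(|z_\eta|+|z|/r\big).
\end{equation}
For $0<\tau<1$ it follows that $\|Z\|_V\le C\|z\|_V$. Also $|Z|$ is comparable to $|z|$ there. On $\{0<\tau<1,\ \xi<T_*\}$, equations \eqref{weak} and \eqref{feedback} become
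\begin{equation}\label{PZ}
PZ=-e^{-\lambda t}g\,\gamma_0+G,\qquad
\langle G,\phi\rangle=-e^{-\lambda t}\Big(\into N_\eta\phi_\eta+\Gamma(N\phi)|_{\eta=0}\Big).
\end{equation}
The term $G$ has the same differential order as $PZ$, and $\zeta$ need not be small in $L^\infty$. Its effect is nevertheless superlinear in a weaker norm.

\begin{lem}\label{super}
Let $J\subset(0,1)$ be an interval with $|z|_{V,J}\le\ep\le1$. Let $\theta(\tau,\xi)$ be measurable, with $|\theta|\le1$ and $\theta=0$ outside $J\times(0,T_*)$. Then
\[
\|P^{-1}(\theta G)\|_{L^2(H)}\le C\ep^{1+\alpha}.
\]
\end{lem}

\begin{proof}
By \eqref{hardy}, $|\zeta|\le C\min(1,r^{-1/2}\|z\|_V)$, so $r^\alpha|\zeta|\le C\|z\|_V^{2\alpha}$. With \eqref{N} this gives, for almost every $(\tau,\xi)$,
\[
\|G\|_{V'}\le C\|z\|_V,\qquad\|r^\alpha G\|_{V'}\le C\|z\|_V^{1+2\alpha}.
\]
Let $B\subset J\times(0,T_*)$ be the set where $\|z\|_V>\sqrt\ep$. Then $|B|\le\ep$.

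Outside $B$ we use \eqref{hardy} and Proposition \ref{basic}(c):
\[
\|P^{-1}(\one_{B^c}\theta G)\|_{L^2(H)}\le2\|r^\alpha P^{-1}(\one_{B^c}\theta G)\|_{L^2(V)}\le C\ep^{1+\alpha}.
\]
On $B$ we use \eqref{hypo2}, the embedding $L^{3/2}(\R^2;V')\subset H^{-1/3}(\R^2;V')$ and H\"older's inequality:
\[
\|P^{-1}(\one_B\theta G)\|_{L^2(H)}\le C|B|^{1/6}\ep\le C\ep^{7/6}.
\]
The lemma follows because $\alpha\le1/6$.
\end{proof}

\subsection{Exact controllability of the nonlinear system}\label{sec42}

\begin{prop}\label{local}
For every $\tau_*\in(0,1)$ there is $\ep_*>0$ with the following property. Let $w_0\in\mathcal K_M$, and suppose that the solution of \eqref{crocco}, \eqref{feedback} with $g=0$ satisfies $\|\zeta(t_0)\|_{L^2(\Omega)}\le\ep_*$ for some $t_0\ge0$. Then there is a smooth $g$, with $|g|\le1$ and supported in $\{t_0\le\tau\le t_0+\tau_*\}$, for which $w=\bw$ in $\{\tau>t_0+\tau_*\}$.
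\end{prop}

\begin{proof}
The constants in A.2 and Proposition \ref{wp} are uniform in time. So we may translate time and write $t_0=0$. For $n\ge n_0$ set
\[
\delta_n=n^{-2},\qquad r_n=e^{-n},\qquad \ep_n=\exp\big(-(1+\alpha/2)^n\big),\qquad s_{n_0}=0,\quad s_{n+1}=s_n+5\delta_n .
\]
We take $n_0$ large; in particular $\sum_{n\ge n_0}6\delta_n<\tau_*$. Below, $K_n$ denotes quantities of the form $\exp(Cn^{16})$, with $C$ independent of $n$ and $n_0$.

We construct $g$ step by step in $\tau$, which Proposition \ref{wp} allows. The induction hypothesis is that $g$ is defined for $\tau<s_n+\delta_n$, that it vanishes for $s_n<\tau<s_n+\delta_n$, and that
\begin{equation}\label{ind}
|z|_{V,(s_n,s_n+\delta_n)}\le\ep_n .
\end{equation}
Once $n_0$ is fixed, this holds for $n=n_0$ by \eqref{en1}, provided $\ep_*$ is small.

Assume it for $n$, and write $s=s_n$, $\delta=\delta_n$. Let $\theta(\tau)$ rise smoothly from $0$ to $1$ inside $(s,s+\delta)$, with $|\theta'|\le2/\delta$, and put
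\[
F=r\rho\,\theta'Z\,\one_{\{0<\xi<T_*\}} .
\]
This function is already determined, and $\|F\|_{L^2(V')}\le C\ep_n/\delta$. Let $g_n$ be the control given by Proposition \ref{lincontrol} with $r_0=r_n$, and define $g=e^{\lambda t}g_n$ for $s+\delta\le\tau<s+6\delta$. By \eqref{cost},
\begin{equation}\label{gn}
\|g_n\|_{C^j}\le C_jK_n\ep_n\qquad(j\ge0).
\end{equation}
In particular $|g|\le1$ if $n_0$ is large. By \eqref{en2},
\[
|z|_{V,(s,s+6\delta)}\le K_n\ep_n\le1 .
\]
On $O=\{\tau<s+6\delta,\ \xi<T_*\}$, equation \eqref{PZ} gives $P(\theta Z)=F-g_n\gamma_0+\theta G$. By causality,
\[
\theta Z=P^{-1}(F-g_n\gamma_0)+P^{-1}(\one_O\theta G)\qquad\text{in }O .
\]
Hence \eqref{gain} and Lemma \ref{super} yield
\[
|z|_{H,(s+4\delta,s+5\delta)}\le K_n\Big(\exp(-ce^n/n^2)+\ep_n^{1+\alpha}\Big).
\]
Since $g=0$ for $s+4\delta<\tau<s+6\delta$, estimate \eqref{en2} gives a bound of the same form for $|z|_{V,(s+5\delta,s+6\delta)}$. As $1+\alpha/2<\min(e,1+\alpha)$, that bound is at most $\ep_{n+1}$ when $n_0$ is large. This completes the induction.

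By \eqref{gn}, the series $g=e^{\lambda t}\sum_ng_n$ converges with all its derivatives. For any $s'>\tau_*$ and any $n$, \eqref{en2} and \eqref{ind} give
\[
|z|_{V,(\tau_*,s')}\le C(s')\Big(\delta_n^{-1/2}\ep_n+\sum_{j\ge n}K_j\ep_j\Big).
\]
Letting $n\to\infty$, we conclude that $z=0$ for $\tau>\tau_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, {\rm(i)} and {\rm(ii)}]
For (i), take $\tau_*=1/2$. By \eqref{decay}, Proposition \ref{local} applies at a time $t_0$ independent of $w_0\in\mathcal K_M$, and we set $T_M=t_0+T_*+1$. For (ii), take $t_0=0$ and $\tau_*<\min(1,T-T_*)$, and note that $|\zeta(0)|\le M|w_0/\bw(0)-1|$.

In both cases $t-\xi>t_0+\tau_*$ for all $\xi\le T_*$ when $t$ is near the final time, so $w=\bw$ at that time. The control \eqref{feedback} is bounded because $z$ is bounded. The bounds on $w/\bw$ are those of Proposition \ref{wp}.
\end{proof}

\subsection{Optimality of the time}

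\begin{proof}[Proof of Theorem \ref{main}, {\rm(iii)}]
The function $p(0)\ge0$ has infinite mass near $\eta=1$. We show that this mass cannot be removed before time $T_*$.

Let $w$ be a solution on $[0,T]$ with $h\in L^2$. Constants may now depend on $w$ and $h$, but not on the integer $n$ below. Put
\[
\ell=\log(e/r),\qquad A=w\bw\le Cr^2\ell,\qquad \mathcal L\phi=Y\phi+A\phi_{\eta\eta}+\beta\phi_\eta .
\]
For $R=\exp(e^{-\mu t}\ell)$ we have $\mathcal LR\le(C-\mu)e^{-\mu t}\ell R$. Fix $\mu$ such that $\mathcal LR\le0$.

\smallskip\noindent\textbf{Claim:} $\sup_{t\le T}\int_\Omega p^-R<\infty$.

Let $\phi_n=(1/R+1/(nr))^{-1}$. This is a concave, increasing and $1$-homogeneous function of $(R,nr)$, and $\mathcal Lr\le Cr$. Hence $\mathcal L\phi_n\le C\phi_n$. At $\eta=0$, both $\phi_n$ and $\partial_\eta\phi_n$ are bounded uniformly in $n$. Apply \eqref{katoineq} to the pair $(\bw,w)$ and integrate by parts in $\eta$. We get
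\[
\frac d{dt}\int_\Omega p^-\phi_n\le C\int_\Omega p^-\phi_n+e(t),\qquad e(t):=C\int_0^{T_*}(1+|h|)\,d\xi .
\]
Since $p^-(0)=0$ and $\phi_n\uparrow R$, the claim follows.

\smallskip
Let $\chi\ge0$ be smooth and nonincreasing, equal to $1$ on a neighbourhood of $(-\infty,0]$, and supported in $(-\infty,T_*-T)$. For $\psi_n=\chi(\xi-t)e^{-R/n}$ we have
\[
\mathcal L\psi_n=e^{-R/n}\Big(-r\chi'-\frac\chi n\mathcal LR+\frac\chi{n^2}AR_\eta^2\Big),
\qquad\text{so}\qquad 0\le\mathcal L\psi_n\le C\ell\le CR .
\]
The function $\psi_n$ vanishes near $\xi=T_*$ for $t\le T$. Test \eqref{weak} with it, and use the claim together with $|p|=p+2p^-$. For $y_n=\int_\Omega p\psi_n$ this gives
\[
y_n'\ge\int_\Omega p\,(\mathcal L\psi_n-\eta b\psi_n)-e(t)\ge-Cy_n-C-e(t).
\]
Now $p(0)=\ep\xi/((1+\ep\xi)\bw(0))$ and $\into d\eta/\bw=\infty$, so $y_n(0)\to\infty$. Therefore $y_n(T)\to\infty$, and $p(T)\not\equiv0$.
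\end{proof}

\appendix

\section{Proof of Proposition \ref{hypo}}\label{app}

We begin with the model operator $P_0$, defined by $\langle P_0Z,\phi\rangle=\into(\rho\,\phi\,YZ+Z_\eta\phi_\eta)$. For $k=(k_1,k_2)\in\R^2$, equip the complexification of $V$ with the norm
\[
\|\phi\|_k^2=\|\phi\|_V^2+\langle k\rangle^{2/3}\|\phi\|_H^2 ,
\]
and let $\|\cdot\|_{k,*}$ be the dual norm. The next proof adapts to our weights the usual sign multiplier from resolvent estimates for shear flows.

\begin{lem}\label{oned}
Let $\omega=rk_1+\eta k_2$. If $\phi\in V$ and $F(\psi)=\into(i\rho\omega\phi\bar\psi+\phi_\eta\bar\psi_\eta)$, then $\|\phi\|_k\le C\|F\|_{k,*}$, with $C$ independent of $k$.
\end{lem}

\begin{proof}
The real part of $F(\phi)$ gives
\begin{equation}\label{re}
\|\phi\|_V^2\le\|F\|_{k,*}\|\phi\|_k .
\end{equation}
By \eqref{hardy}, this suffices when $n:=\max(|k_1|,|k_2|)\le1$. So let $n>1$, and let $r_c\in[0,1]$ minimize $|\omega|$. As $\omega$ is affine with end values $k_1$ and $k_2$, we have $|\omega|\ge n|r-r_c|$. Define
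\[
\Theta=\operatorname{sgn}(\omega)\min\big(1,\ n^{1/3}|\sqrt r-\sqrt{r_c}|\big).
\]
Then $|\Theta_\eta|\le n^{1/3}r^{-1/2}$, so $\|\Theta_\eta\phi\|_{L^2}+\|\Theta\phi\|_k\le C\|\phi\|_k$.

Where $|\Theta|=1$ we have $|\omega|\ge n^{2/3}\sqrt r$, and hence $\rho\omega\Theta\ge cn^{2/3}/r$ by \eqref{rho}. Elsewhere $\omega\Theta\ge0$. The imaginary part of $F(\Theta\phi)$ therefore gives
\[
n^{2/3}\int_{\{|\Theta|=1\}}\frac{|\phi|^2}r\le C\big(\|F\|_{k,*}+\|\phi\|_V\big)\|\phi\|_k .
\]
On the remaining set we use
\[
|\phi(\eta)|^2\le2\int_\eta^1|\phi\phi_\eta|\le2\sqrt r\,\|\phi\|_H\|\phi\|_V,\qquad \int_{\{|\Theta|<1\}}\frac{dr}{\sqrt r}\le4n^{-1/3}.
\]
These give $n^{2/3}\int_{\{|\Theta|<1\}}|\phi|^2/r\le8\|\phi\|_k\|\phi\|_V$. Altogether $\|\phi\|_k\le C(\|F\|_{k,*}+\|\phi\|_V)$, and we conclude by \eqref{re} and Young's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hypo}]
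Let $\mathcal E$ be the space with norm
\[
\|Z\|_{\mathcal E}^2=\|Z\|_{L^2(V)}^2+\|\jD^{1/3}Z\|_{L^2(H)}^2 .
\]
By Lax--Milgram at each frequency, Lemma \ref{oned} and Plancherel's theorem, $\|P_0^{-1}F\|_{\mathcal E}\le C\|F\|_{\mathcal E'}$.

Let $F\in L^2(V')$, $Z=P^{-1}F$ and $Z_0=P_0^{-1}F$. The operator $P_0-P$ is bounded from $L^2(V)$ to $L^2(V')$. From $P(Z-Z_0)=(P_0-P)Z_0$ and \eqref{coercive} we get $\|Z\|_{L^2(V)}\le C\|F\|_{\mathcal E'}$. Then $P_0Z=F+(P_0-P)Z$ gives
\[
\|Z\|_{\mathcal E}\le C\|F\|_{\mathcal E'} .
\]
Apply this to $e^{\Phi_1(D)}Z$, where $\Phi_1$ is $2\nu_0$-slow. The commutator is absorbed by \eqref{comm}, as in Proposition \ref{basic}(a). So, for small $\nu_0$,
\begin{equation}\label{last}
\|e^{\Phi_1(D)}P^{-1}F\|_{\mathcal E}\le C\|e^{\Phi_1(D)}F\|_{\mathcal E'} .
\end{equation}
Note that $\|F\|_{\mathcal E'}\le\|F\|_{L^2(V')}$. Since $r\rho\le C/r$, we also have $\|r\rho f\|_{\mathcal E'}\le C\|\jD^{-1/3}f\|_{L^2(H)}$.

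Finally, $\Phi_0=\frac12\log(1+\nu_0|k|^{2/3})$ is $\nu_0$-slow, and $e^{\Phi_0}$ is comparable to $\langle k\rangle^{1/3}$. Taking $\Phi_1=\Phi+\Phi_0$ in \eqref{last} gives \eqref{hypo1}, and taking $\Phi_1=-\Phi_0$ gives \eqref{hypo2}.
\end{proof}

\end{document}
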